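\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\pZ}{\widehat{\Z}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
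\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fit}{Fit}

\title{The Profinite Genus of Solvable Groups of Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine whether the finiteness theorem of Grunewald, Pickel and Segal extends from polycyclic groups to finitely generated residually finite groups of finite rank. It does not: there are infinitely many finitely presented metabelian groups of Hirsch length four with the same finite quotients. However, we prove that the genus of every group in this class lies in finitely many commensurability classes, and we give a $p$-adic condition that is necessary and sufficient for it to be finite. The proof combines an analysis of the twist induced by a profinite isomorphism with finiteness theorems for algebraic groups.
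\end{abstract}
\maketitle

\section{Introduction}

The finite quotients of a finitely generated group $\Gamma$ are encoded in its profinite completion $\hG$, and it is a basic problem to decide how close they come to identifying $\Gamma$. Following \cite{GZ}, the \emph{genus} $\gen(\Gamma)$ of a finitely generated residually finite group $\Gamma$ is the set of isomorphism classes of finitely generated residually finite groups $\Delta$ with $\hD\cong\hG$. Equivalently, $\Delta$ and $\Gamma$ have the same finite quotients \cite{DFPR}. Thus $\Gamma$ is profinitely rigid in the absolute sense when its genus has one element.

The main finiteness theorem for solvable groups is due to Grunewald, Pickel and Segal \cite{GPS}. Building on Pickel's work on nilpotent groups \cite{Pic71}, they showed that only finitely many virtually polycyclic groups can share a profinite completion. As virtual polycyclicity is detected by finite quotients \cite{SW}, these groups have finite genus. Segal has recently shown that their profinite isomorphism problem is decidable as well \cite{Seg26}. For solvable groups in general, finiteness fails: the genus can be infinite for metabelian groups \cite{Pic74} and uncountable in derived length four \cite{NS}. These counterexamples have infinite rank, where a group has \emph{finite rank} if there is a uniform bound on the number of generators of its finitely generated subgroups.

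This leaves open whether the theorem of Grunewald, Pickel and Segal holds for finitely generated residually finite groups of finite rank. These are the finitely generated virtually solvable subgroups of the groups $\GL_n(\Q)$. They are also the finitely generated residually finite groups of polynomial subgroup growth \cite{LMS, LS}. To our knowledge, the genus of a group in this class that is not virtually polycyclic has been studied only in particular families. The best known is that of the solvable Baumslag--Solitar groups, which Wykowski showed to be profinitely rigid \cite{Wyk}.

Recently, Nikolov and Wykowski proved that the lamplighter groups $\Z^n\wr\Z$ are profinitely rigid \cite{NW}. Their idea is to locate a counterpart of the base group inside an unknown group $\Delta$ by studying the conjugation action of $\Delta$. A profinite isomorphism then becomes a twisted isomorphism of the two bases, and it remains to remove the twist. In this article we take a similar step for the Fitting subgroup, and we settle the question above. The answer is negative, as is shown by the groups
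\begin{equation}\label{Eq::Example}
\Gamma_{p,k}=\Z[1/p]^2\rtimes\langle s,t\rangle,\qquad
s=\begin{pmatrix}p&p\\0&p\end{pmatrix},\quad t=\begin{pmatrix}1&p^k\\0&1\end{pmatrix}.
\end{equation}

\begin{restatable}{theoremA}{ThmA}\label{Thm::A}
Let $p$ be a prime. The groups $\Gamma_{p,k}$ with $k\geq0$ are finitely presented torsion-free metabelian groups of finite rank and of Hirsch length four. They are pairwise non-isomorphic, and they all have the same profinite completion.
\end{restatable}

Our main result shows that finiteness can fail only in a restricted way. The \emph{spectrum} of $\Gamma$ is the set $S$ of primes $p$ for which the quasicyclic group $C_{p^\infty}$ is a section of $\Gamma$. It is finite for the groups under consideration, and it is empty for virtually polycyclic groups. Call two groups \emph{$S$-commensurable} if they embed in a common group as subgroups whose indices are finite and have no prime factor outside $S$.

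\begin{restatable}{theoremA}{ThmB}\label{Thm::B}
Let $\Gamma$ be a finitely generated residually finite group of finite rank, with spectrum $S$. There is a finite subset $\mathcal{R}\subseteq\gen(\Gamma)$ such that every group in $\gen(\Gamma)$ is $S$-commensurable with a member of $\mathcal{R}$. In particular, $\gen(\Gamma)$ lies in finitely many commensurability classes.
\end{restatable}

The case $S=\emptyset$ is the theorem of Grunewald, Pickel and Segal, which we do not use in the proof. We can also say exactly when the genus is finite. The group $\Gamma$ has a torsion-free normal subgroup $\Gamma^\circ$ of finite index whose Fitting subgroup $N$ is nilpotent with $\Gamma^\circ/N$ free abelian. Fix one, and put $Q=\Gamma/N$.

A \emph{marked group} is a finitely generated extension $\Delta$ of $Q$ by a torsion-free nilpotent group of finite rank. Two marked groups are \emph{locally isomorphic} if, for each prime $p$, they become isomorphic extensions of $Q$ when the kernels are replaced by their pro-$p$ completions. Replacing the kernel by its Mal'cev completion over $\Q$ or $\Q_p$ instead gives extensions $\Delta(\Q)$ and $\Delta(\Q_p)$. The latter has a canonical normal subgroup $D_p$ which finite quotients do not see; it is defined in Section~\ref{Sec::Local}. We say that $\Delta(\Q)$ is \emph{tight at $p$} if the homomorphism
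\begin{equation}\label{Eq::Tight}
\Aut\big(\Delta(\Q_p)\big)\longrightarrow\Aut\big(\Delta(\Q_p)/D_p\big)
\end{equation}
has cocompact image. Here automorphisms are required to be algebraic on the kernel and trivial on $Q$.

\begin{restatable}{theoremA}{ThmC}\label{Thm::C}
Let $\Gamma$ be a finitely generated residually finite group of finite rank, with spectrum $S$, marked as above.
\begin{enumerate}[(i)]
\item The genus $\gen(\Gamma)$ consists of the isomorphism classes of the marked groups $\Delta$ that are locally isomorphic to $\Gamma$.
\item These marked groups have only finitely many rational completions $\Delta(\Q)$, up to isomorphism.
\item The genus $\gen(\Gamma)$ is finite if and only if each of these completions is tight at each $p\in S$.
\end{enumerate}
\end{restatable}

One consequence is that the Hirsch length in Theorem~\ref{Thm::A} is the least possible.

\begin{corollaryA}\label{Cor::D}
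Let $\Gamma$ be a finitely generated residually finite group of finite rank. If the Fitting subgroup of $\Gamma$ is virtually abelian, or if $\Gamma$ has Hirsch length at most three, then $\gen(\Gamma)$ is finite.
\end{corollaryA}

The argument runs as follows. Section~\ref{Sec::Prelims} collects preliminary results, and Section~\ref{Sec::Local} describes the part of a marked group that is visible at each prime. In Section~\ref{Sec::Twist} we find the counterpart of $N$ in a group $\Delta$ with $\hD\cong\hG$. In \cite{NW} the twist is harmless because a free module is isomorphic to all its twists. This is not available here. We show instead that the eigenvalues of the conjugation action force the image of $\Delta$ in $\hQ$ to be a conjugate of $Q$. Sections~\ref{Sec::Rational} and~\ref{Sec::Lattices} turn the genus into a union of adelic orbit spaces, and Section~\ref{Sec::Final} proves the theorems.

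Several ingredients are classical. The use of the finiteness theorems of Borel and Borel--Serre goes back to \cite{Pic71, GPS}. Chevalley's theorem on units \cite{Che}, which is related to our Lemma~\ref{Lem::Units}, already plays a part in the polycyclic theory \cite{Seg83}. The isomorphisms in Theorem~\ref{Thm::A} raise a generator to a power in $\pZ^\times$, a device familiar from Baumslag's examples \cite{Bau}.

\section{Preliminary Results}\label{Sec::Prelims}

In this section, we record the results we need on groups of finite rank, algebraic groups and units of number fields. We write $\A$ for the ring of finite adeles of $\Q$. The phrase ``almost all'' means all but finitely many.

\subsection{Groups of Finite Rank}
The first two assertions below are due to Mann and Segal \cite{MS}; see also \cite[Chapter 5]{LS}. The others belong to the structure theory of solvable minimax groups \cite[Chapter 5]{LR}.

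\begin{theorem}\label{Thm::Rank}
A finitely generated residually finite group $\Gamma$ has finite rank if and only if the ranks of its finite quotients are bounded. In that case $\Gamma$ is virtually a solvable minimax group. Moreover, its spectrum is finite, it is virtually torsion-free, its Fitting subgroup $\Fit(\Gamma)$ is nilpotent, and $\Gamma/\Fit(\Gamma)$ is virtually abelian.
\end{theorem}

To obtain the subgroup $\Gamma^\circ$ of the introduction, take a torsion-free normal subgroup of finite index whose image in $\Gamma/\Fit(\Gamma)$ is free abelian. Then $N=\Fit(\Gamma^\circ)=\Gamma^\circ\cap\Fit(\Gamma)$.

\subsection{Finiteness Theorems for Algebraic Groups}
The algebraic groups in the following two theorems need not be connected.

\begin{theorem}[Theorem 5.1 in \cite{Bor}]\label{Thm::Borel}
Let $\bA$ be a linear algebraic group over $\Q$ and let $\Omega\leq\bA(\A)$ be an open subgroup. Then $\bA(\Q)\backslash\bA(\A)/\Omega$ is finite.
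\end{theorem}

\begin{theorem}[Section 7 in \cite{BS}]\label{Thm::BorelSerre}
Let a linear algebraic group $\bP$ act on a variety $X$ over $\Q$, let $x\in X(\Q)$, and let $S$ be a finite set of primes. The points of $X(\Q)$ that lie in $\bP(\Q_p)x$ for every $p\notin S$ fall into finitely many $\bP(\Q)$-orbits.
\end{theorem}

The second statement is the orbit form of \cite[Th\'eor\`eme 7.1]{BS}. That theorem, applied to the stabiliser $\bA$ of $x$, says that $H^1(\Q,\bA)\to\prod_{p\notin S}H^1(\Q_p,\bA)$ has finite fibres.

\subsection{Unipotent Groups}\label{Sub::Unipotent}
Let $F$ be a unipotent algebraic group over $\Q$. A subgroup $N\leq F(\Q)$ is \emph{full} if it is Zariski dense, or equivalently if it contains a positive power of every element of $F(\Q)$. By Mal'cev's theory, every torsion-free nilpotent group of finite rank is a full subgroup of some $F(\Q)$, and isomorphisms between full subgroups extend uniquely to the algebraic groups \cite{LR, Seg83}.

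Likewise, a topological isomorphism between open subgroups of unipotent groups over $\Q_p$ extends uniquely to an algebraic isomorphism. Indeed, its derivative integrates to an algebraic isomorphism. The two maps agree near the identity, and hence everywhere by uniqueness of roots.

For a full subgroup $N$, write $N_p$ and $N_\A$ for its closures in $F(\Q_p)$ and $F(\A)$.

\begin{lemma}\label{Lem::Adeles}
The group $F(\Q)$ is dense in $F(\A)$. The map $N\mapsto N_\A$ is a bijection from the full subgroups of $F(\Q)$ to the open subgroups of $F(\A)$, with inverse $\Omega\mapsto\Omega\cap F(\Q)$. It preserves inclusions, normality and indices. Moreover, $N_\A=F(\A)\cap\prod_pN_p$.
\end{lemma}
\begin{proof}
Choose a finitely generated full subgroup $M\leq N$. A Mal'cev basis of $M$ identifies the variety $F$ with an affine space in such a way that $M$ becomes $\Z^n$. Hence $F(\Q)$ is dense in $F(\A)$, the group $M_\A=\prod_pM_p$ is compact and open, and $M_\A\cap F(\Q)=M$. It follows that $N_\A=NM_\A$ is open and that $N_\A\cap F(\Q)=N$.

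Conversely, an open subgroup $\Omega$ is the closure of $\Omega\cap F(\Q)$. This intersection is full, since it contains a subgroup of finite index in $M$. If $N\leq N'$, then $N'_\A=N'N_\A$ and $N'\cap N_\A=N$, so indices are preserved. Normality passes to closures and to intersections. The last formula follows on writing $N$ as the directed union of its finitely generated subgroups containing $M$.
\end{proof}

\subsection{Profinite Units}
Let $K$ be a number field and let $E\leq K^\times$ be finitely generated. For almost all primes $\fp$ of $K$, the group $E$ lies in the unit group $\mathcal{O}_\fp^\times$ of the completion $K_\fp$. The inclusion then extends to a continuous homomorphism $\widehat E\to\mathcal{O}_\fp^\times$, which we write as $b\mapsto b_\fp$. We shall use that an inclusion $E\leq E'$ of finitely generated abelian groups induces an inclusion $\widehat E\leq\widehat{E'}$ with $\widehat E\cap E'=E$.

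The following lemma is proved by the Kummer-theoretic method of \cite{Che, Sch}.

\begin{lemma}\label{Lem::Units}
Let $b\in\widehat E$. If there is a non-zero polynomial $f\in K[X]$ with $f(b_\fp)=0$ for almost all $\fp$, then $b\in E$.
\end{lemma}
\begin{proof}
By the preceding remark we may enlarge $K$ and $E$. So assume that $f$ splits in $K$, and that $E$ is the group of $\Sigma$-units for a finite set of primes $\Sigma$ and contains the non-zero roots $a_1,\dots,a_n$ of $f$. Let $w$ be the number of roots of unity in $K$.

Suppose that $b\notin E$. The torsion of $\widehat E$ lies in $E$, so each $b_j=b/a_j$ has infinite order. Choose $m$ such that each $b_j$ has order greater than $nw$ in $\widehat E/\widehat E^m=E/E^m$, and let $e_j\in E$ represent $b_j$ in this quotient.

Put $L=K(\mu_m)$. The group $E/E^m$ embeds in $K^\times/K^{\times m}$, and the kernel of $K^\times/K^{\times m}\to L^\times/L^{\times m}$ is $H^1(\Gal(L/K),\mu_m)$. This cohomology group is killed by $m$. As the Galois group is abelian, it is also killed by $a-1$ for every $a\in\Gal(L/K)\leq(\Z/m)^\times$. The greatest common divisor of these integers is $|\mu_m\cap K|$, which divides $w$. Hence each $e_j$ has order greater than $n$ in $L^\times/L^{\times m}$.

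Let $L'=L(e_1^{1/m},\dots,e_n^{1/m})$, which is Galois over $K$. By Kummer theory, the stabiliser of $e_j^{1/m}$ has index greater than $n$ in $\Gal(L'/L)$. So some $g\in\Gal(L'/L)$ lies in none of these $n$ stabilisers. By Chebotarev's theorem, $g$ is a Frobenius element for infinitely many primes $\fp\notin\Sigma$ of $K$. For such $\fp$ no $e_j$ is an $m$-th power in $K_\fp$, since $g$ moves every $m$-th root of $e_j$. Therefore $(b_j)_\fp\neq1$ for all $j$, and so $f(b_\fp)\neq0$. This is a contradiction.
\end{proof}

\section{Local Completions}\label{Sec::Local}

In this section, we describe the profinite completion of a marked group one prime at a time. Here $Q$ may be any finitely generated virtually abelian group. Fix a free abelian normal subgroup $Q^\circ$ of finite index in $Q$. A \emph{$Q$-isomorphism} between extensions of $Q$ is an isomorphism that commutes with the maps to $Q$.

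Let $\Delta$ be a marked group with kernel $N$, and let $\Delta^\circ$ be the preimage of $Q^\circ$. Realise $N$ as a full subgroup of $F(\Q)$, let $\ff$ be the Lie algebra of $F$, and put $\ff_p=\ff\otimes\Q_p$. Conjugation gives an action of $\Delta$ on $F$ and on $\ff$. The normal subgroup $N$ acts unipotently, and hence trivially on composition factors. So $\Delta^\circ$ acts by triangular matrices over some number field. The diagonal characters factor through $Q^\circ$, and we call them the \emph{weights} of $\Delta$.

Let $\iota\colon N\to P$ be a $\Delta$-equivariant homomorphism such that each $n\in N$ acts on $P$ as conjugation by $\iota(n)$. The \emph{pushout} $(P\rtimes\Delta)/\{(\iota(n)^{-1},n):n\in N\}$ is then an extension of $Q$ by $P$. We use two cases.
\begin{itemize}
\item For a field $k\supseteq\Q$ and $P=F(k)$ we obtain $\Delta(k)$. An isomorphism between groups of this kind, or between their quotients by algebraic subgroups of the kernel, will mean a $Q$-isomorphism that is $k$-algebraic on the kernels.
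\item For $P$ the pro-$p$ completion of $N$ we obtain $\Delta_{(p)}$. An isomorphism between groups of this kind will mean a continuous $Q$-isomorphism.
\end{itemize}
In $\Delta_{(p)}$ and $\Delta(\Q_p)$ the subgroup $P$ is declared open. Thus $\Delta$ and $\Delta'$ are locally isomorphic when $\Delta_{(p)}\cong\Delta'_{(p)}$ for all $p$. We write $\Delta_p=N_p\Delta$ for the closure of $\Delta$ in $\Delta(\Q_p)$.

Let $\fd_p\leq\ff_p$ be the smallest $\Delta(\Q_p)$-invariant subspace such that all eigenvalues of all elements of $\Delta(\Q_p)$ on $\ff_p/\fd_p$ are $p$-adic units. It exists because this condition is preserved by intersections. Being invariant under $F(\Q_p)$, it is an ideal. We put $D_p=\exp(\fd_p)$. This subgroup depends only on $\Delta(\Q_p)$, so the homomorphism \eqref{Eq::Tight} is defined.

\begin{proposition}\label{Prop::Local}
Let $\Delta$ be a marked group with kernel $N$.
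\begin{enumerate}[(a)]
\item For each $p$ we have $D_p\leq N_p$, and $N_p/D_p$ is a torsion-free pro-$p$ group.
\item For any lattice $L\subseteq\ff$, we have $N_p=\exp(L\otimes\Z_p)$ and $D_p=1$ for almost all $p$. Also $D_p=1$ whenever $p$ is not in the spectrum of $\Delta$.
\item The group $\Delta$ is residually finite, and the closure of $N$ in $\hD$ is $\widehat N=\prod_pN_p/D_p$. In particular, $\Delta_{(p)}=\Delta_p/D_p$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $\Delta$ is finitely generated and $Q$ is finitely presented, $N$ is the normal closure in $\Delta$ of a finite set $Y$.

(a) Let $D$ be generated by the one-parameter subgroups $\exp(\Q_pX)$ that lie in $N_p$. By the Campbell--Hausdorff formula and its inversion, $D=\exp(\fd)$ for a Lie subalgebra $\fd\leq\ff_p$. It is normalised by $\Delta$, and so by $\Delta(\Q_p)$, as $N$ is Zariski dense.

We claim that $N_p/D$ is compact. If not, its logarithm contains an unbounded sequence $X_i$. After passing to a subsequence, $p^{j_i}X_i\to X\neq0$ for some integers $j_i\to\infty$. For each $\lambda\in\Q_p$ we have $\lambda p^{j_i}\in\Z_p$ for large $i$. Hence $\exp(\lambda X)=\lim\exp(\lambda p^{j_i}X_i)$ lies in $N_p/D$, which contradicts the definition of $D$.

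Thus $\Delta$ normalises a compact open subgroup of $F(\Q_p)/D$, and so it has unit eigenvalues on $\ff_p/\fd$. The same holds for $\Delta(\Q_p)$, because $F(\Q_p)$ acts trivially on composition factors. Hence $D_p\leq D$.

For the converse, note that over a finite extension of $\Q_p$ the finitely generated group $\Delta^\circ$ acts on $\ff_p/\fd_p$ by triangular matrices with units on the diagonal. Conjugating by a diagonal matrix makes its generators integral. So $\Delta$ acts boundedly on $\ff_p/\fd_p$, and the conjugates of $Y$ form a bounded subset of $F(\Q_p)/D_p$. A bounded set of unitriangular matrices generates a bounded group, again by a diagonal conjugation. Hence the image of $N_p$ in $F(\Q_p)/D_p$ is compact, which gives $D\leq D_p$. Finally, compact subgroups of unipotent groups over $\Q_p$ are torsion-free and pro-$p$.

(b) Let $M\leq N$ be a finitely generated full subgroup containing $Y$. For almost all $p$ we have $M_p=\exp(L\otimes\Z_p)$, and the generators of $\Delta$ preserve $L\otimes\Z_p$. For these primes $N_p=M_p$ is compact, so $D_p=1$.

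Now let $p$ lie outside the spectrum. Each upper central factor $Z$ of $N$ is a torsion-free abelian group of finite rank with no section $C_{p^\infty}$. So $Z\otimes\Z_p$ is a $\Delta$-invariant lattice in $Z\otimes\Q_p$. These spaces are the upper central factors of $\ff_p$, so all eigenvalues on $\ff_p$ are units and $D_p=1$.

(c) By Lemma~\ref{Lem::Adeles} and (b), the finite-index subgroups of $N$ correspond to the open finite-index subgroups of $N_\A=\prod_pN_p$. The latter all contain the divisible group $\prod_pD_p$, and the quotient by this group is profinite. So $\widehat N=\prod_pN_p/D_p$, and $N$ embeds in $\widehat N$ by (b).

The subgroup $N^m$ generated by the $m$-th powers has finite index in $N$, as $N$ is nilpotent of finite rank. The group $\Delta/N^m$ is finitely generated and finite-by-(virtually abelian), so it is residually finite. Hence $\Delta$ induces the full profinite topology on $N$ and is itself residually finite.
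\end{proof}

\begin{lemma}\label{Lem::LocalIso}
Let $\Delta$ and $\Delta'$ be marked groups.
\begin{enumerate}[(a)]
\item Every isomorphism $\Delta_{(p)}\to\Delta'_{(p)}$ extends to an isomorphism $\Delta(\Q_p)/D_p\to\Delta'(\Q_p)/D'_p$.
\item If $\Delta$ and $\Delta'$ are locally isomorphic, then $\hD\cong\widehat{\Delta'}$. Moreover, $D'_p=1$ and $\Delta(\Q_p)\cong\Delta'(\Q_p)$ for every prime $p$ with $D_p=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The restriction to $N_p/D_p$ extends uniquely to an algebraic isomorphism $F(\Q_p)/D_p\to F'(\Q_p)/D'_p$, by Section~\ref{Sub::Unipotent}. By uniqueness, the extension is equivariant. It therefore induces an isomorphism of pushouts.

(b) The finite nilpotent group $N/N^m$ is the product of its Sylow subgroups. So $\Delta/N^m$ is the fibre product over $Q$, for $p\mid m$, of the quotients of $\Delta_{(p)}$ by the closed subgroup generated by the $m$-th powers in its kernel. Hence $\Delta/N^m\cong\Delta'/N'^m$ for all $m$. Every finite quotient factors through one of these groups, so $\hD\cong\widehat{\Delta'}$ by \cite{DFPR}.

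By (a), we have $\dim\ff-\dim\fd_p=\dim\ff'-\dim\fd'_p$ for all $p$. Taking $p$ large gives $\dim\ff=\dim\ff'$. Hence $\dim\fd_p=\dim\fd'_p$ for all $p$, and the last assertion follows from (a).
\end{proof}

\section{Removing the Twist}\label{Sec::Twist}

From now on $\Gamma$ is a finitely generated residually finite group of finite rank, with spectrum $S$. We mark it by $Q=\Gamma/N$ with $N=\Fit(\Gamma^\circ)$ as in the introduction, and we put $Q^\circ=\Gamma^\circ/N$. The purpose of this section is to prove that every group in the genus of $\Gamma$ is an extension of the same discrete group $Q$.

\begin{proposition}\label{Prop::Untwist}
Let $\Delta$ be a finitely generated residually finite group with $\hD\cong\hG$. There is an epimorphism $\Delta\to Q$ which makes $\Delta$ a marked group locally isomorphic to $\Gamma$.
\end{proposition}

Let $\chi_1,\dots,\chi_n$ be the weights of $\Gamma$, listed with multiplicity. They take values in a finitely generated subgroup $E$ of the multiplicative group of a number field $K$.

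\begin{lemma}\label{Lem::Weights}
The homomorphism $\chi=(\chi_1,\dots,\chi_n)\colon Q^\circ\to E^n$ is injective.
\end{lemma}
\begin{proof}
Suppose that all weights are trivial on $\gamma\in\Gamma^\circ$. Then $\langle N,\gamma\rangle$ acts unitriangularly on $\ff$. So $N$ has a finite series of subgroups, normal in $\langle N,\gamma\rangle$, on whose factors this group acts trivially. Hence $\langle N,\gamma\rangle$ is nilpotent. It is normal in $\Gamma^\circ$ because $Q^\circ$ is abelian, so $\gamma\in\Fit(\Gamma^\circ)=N$.
\end{proof}

Let $\Delta$ be as in Proposition~\ref{Prop::Untwist}. We identify $\hD$ with $\hG$ and use a bar for closures in this group, so that $\hG/\overline N=\hQ$. Define
\[
N'=\Delta\cap\overline N,\qquad \Delta^\circ=\Delta\cap\overline{\Gamma^\circ},
\]
and let $Q'\cong\Delta/N'$ be the image of $\Delta$ in $\hQ$. The group $N'$ is the candidate for the counterpart of $N$, but we do not yet know that it is dense in $\overline N$.

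By Theorem~\ref{Thm::Rank}, the group $\Delta$ has finite rank. By Proposition~\ref{Prop::Local}, the group $\overline N$ is torsion-free and nilpotent. As $Q'$ is finitely generated and virtually abelian, $\Delta$ is a marked group over $Q'$. Write $\ff'$ for the Lie algebra attached to $N'$.

\begin{lemma}\label{Lem::Discrete}
The image of $\Delta^\circ$ in $\widehat{Q^\circ}$ is $Q^\circ$.
\end{lemma}
\begin{proof}
Fix $\delta\in\Delta^\circ$. We compute its eigenvalues in two ways.

By Proposition~\ref{Prop::Local}, for almost all $p$ the Sylow pro-$p$ subgroups of $\overline{N'}$ and $\overline N$ are the $p$-adic Lie groups $N'_p\trianglelefteq N_p$, with Lie algebras $\ff'_p\leq\ff_p$. Conjugation gives a continuous action of $\hG$ on $\ff_p$, whose restriction to $\Delta$ induces the natural action on $\ff'_p$. The group $\Delta^\circ/N'$ is abelian, and hence so is $\overline{\Gamma^\circ}/\overline{N'}$. So $\delta$ acts trivially on $N_p/N'_p$ and on $\ff_p/\ff'_p$. Every eigenvalue of $\delta$ on $\ff_p$ is therefore a root of
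\[
f(X)=(X-1)\det(X-\delta\mid\ff')\in\Q[X],
\]
a polynomial that does not depend on $p$.

On the other hand, extend the weights to continuous homomorphisms $\widehat\chi_i\colon\overline{\Gamma^\circ}\to\widehat{Q^\circ}\to\widehat E$. For almost all $p$, and all primes $\fp\mid p$ of $K$, the identity
\[
\det(X-g\mid\ff_p)=\prod_{i=1}^n\big(X-\widehat\chi_i(g)_\fp\big)
\]
holds for $g\in\Gamma^\circ$. By continuity it holds for all $g\in\overline{\Gamma^\circ}$. Taking $g=\delta$, we find that $f(\widehat\chi_i(\delta)_\fp)=0$ for almost all $\fp$. Lemma~\ref{Lem::Units} now gives $\widehat\chi_i(\delta)\in E$ for every $i$.

By Lemma~\ref{Lem::Weights}, the map $\chi$ identifies $Q^\circ$ with a subgroup of $E^n$, and then $\widehat{Q^\circ}\cap E^n=Q^\circ$. So the image of $\delta$ lies in $Q^\circ$. The image of $\Delta^\circ$ is thus a subgroup of $Q^\circ$ that is dense in $\widehat{Q^\circ}$, and such a subgroup is all of $Q^\circ$.
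\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Untwist}]
The subgroup $Q^\circ$ is normal in $\hQ=Q\widehat{Q^\circ}$. By Lemma~\ref{Lem::Discrete}, both $Q/Q^\circ$ and $Q'/Q^\circ$ are complements to $W=\widehat{Q^\circ}/Q^\circ$ in $\hQ/Q^\circ$. The group $W$ is a direct power of $\pZ/\Z$, so it is uniquely divisible and $H^1(Q/Q^\circ,W)=0$. Hence the two complements are conjugate. After replacing $\Delta$ by a conjugate in $\hG$, we may assume that $Q'=Q$.

Now $\Delta$ is a marked group over $Q$, and the projection
\[
\hQ=\hD/\overline{N'}\longrightarrow\hG/\overline N=\hQ
\]
is the identity on $Q$. It is therefore an isomorphism, so $\overline{N'}=\overline N$. Thus $\overline{N'}\Delta$ and $\overline N\Gamma$ are the same subgroup of $\hG$, namely the preimage of $Q$. Factor out the product of the Sylow pro-$\ell$ subgroups of $\overline N$ for $\ell\neq p$. By Proposition~\ref{Prop::Local}(c), the quotient is both $\Delta_{(p)}$ and $\Gamma_{(p)}$.
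\end{proof}

To compare abstract isomorphisms with $Q$-isomorphisms, we also need to know that the marking is almost unique.

\begin{lemma}\label{Lem::Markings}
Up to composition with inner automorphisms of $Q$, a group $\Delta$ has only finitely many markings $\pi\colon\Delta\to Q$ that make it locally isomorphic to $\Gamma$. In particular, these markings give finitely many $Q$-isomorphism classes.
\end{lemma}
\begin{proof}
There are finitely many homomorphisms $\Delta\to Q/Q^\circ$, so we may fix the one induced by $\pi$. Let $\Delta^\circ$ be its kernel. By Lemma~\ref{Lem::LocalIso} we have $\Delta(\Q_p)\cong\Gamma(\Q_p)$ for some $p$. So each element of $Q^\circ$ has the same characteristic polynomial for $\Delta$ as for $\Gamma$, and by linear independence of characters the weights of $\Delta$ are $\chi_1,\dots,\chi_n$.

By Lemma~\ref{Lem::Weights}, no element of $\Delta^\circ$ outside $\ker\pi$ acts unipotently on the Lie algebra of $\ker\pi$. Hence $\ker\pi=\Fit(\Delta^\circ)$. Any two markings of the kind considered therefore differ by an automorphism of $Q$ that is trivial on $Q/Q^\circ$ and permutes the set of weights.

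By Lemma~\ref{Lem::Weights} again, the group of these automorphisms acts on $Q^\circ$ through a finite group. The kernel of this action is the group of cocycles $Z^1(Q/Q^\circ,Q^\circ)$. The coboundaries are inner automorphisms, and they have finite index because $H^1(Q/Q^\circ,Q^\circ)$ is finite. This proves the first assertion. The second follows because inner automorphisms of $Q$ lift to $\Delta$.
\end{proof}

\section{Rational Completions}\label{Sec::Rational}

In this section, we pass from local information to the rational completion.

\begin{proposition}\label{Prop::Forms}
As $\Delta$ ranges over the marked groups that are locally isomorphic to $\Gamma$, the extensions $\Delta(\Q)$ fall into finitely many isomorphism classes.
\end{proposition}

We first put coordinates on extensions. Fix a finite presentation
\[
Q=\langle q_1,\dots,q_r\mid w_1,\dots,w_e\rangle.
\]
Let $F$ be a unipotent group over a field $k_0$ of characteristic zero. The group $\Aut(F)$ is the automorphism group of the Lie algebra of $F$, so it is linear algebraic. Put
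\[
X=\Aut(F)^r\times F^e,\qquad \bP=F^r\rtimes\Aut(F).
\]

Let $k\supseteq k_0$ be a field, and let $G$ be an extension of $Q$ by $F(k)$ which acts on $F$ by algebraic automorphisms. A choice of lifts $g_i\in G$ of the generators $q_i$ gives a point $x=(\tau_i,c_j)\in X(k)$, where $\tau_i$ is conjugation by $g_i$ and $c_j=w_j(g_1,\dots,g_r)$. This point is unchanged by extension of scalars.

\begin{lemma}\label{Lem::Coordinates}
There is an algebraic action of $\bP$ on $X$ such that two extensions of $Q$ by $F(k)$ are isomorphic if and only if their points lie in one $\bP(k)$-orbit. The map
\begin{equation}\label{Eq::AutCoordinates}
\beta\longmapsto\Big(\big(g_i\,\beta(g_i)^{-1}\big)_{i},\ \beta|_F\Big)
\end{equation}
identifies $\Aut(G)$ with the stabiliser of $x$ in $\bP(k)$.
\end{lemma}
\begin{proof}
Let $H_\tau$ be the semidirect product of $F(k)$ with the free group on $g_1,\dots,g_r$, where $g_i$ acts by $\tau_i$. Then $G$ is the quotient of $H_\tau$ by the relations $w_j(g_1,\dots,g_r)=c_j$. So $x$ determines $G$ together with its lifts.

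Let $a\in\Aut(F)$ send $(\tau_i,c_j)$ to $(a\tau_ia^{-1},a(c_j))$. Let $(f_i)\in F^r$ send it to
\[
\Big(\operatorname{inn}(f_i)\,\tau_i,\ \ w_j(f_1g_1,\dots,f_rg_r)\,w_j(g_1,\dots,g_r)^{-1}c_j\Big),
\]
where the words are evaluated in $H_\tau$. These formulas are regular and define an action of $\bP$. The first changes the identification of the kernel with $F$, and the second replaces the lifts $g_i$ by $f_ig_i$. An isomorphism of extensions is determined by its restriction to the kernel and the images of the lifts, so both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Forms}]
By Proposition~\ref{Prop::Local}(b) and Lemma~\ref{Lem::LocalIso}, we have $\Delta(\Q_p)\cong\Gamma(\Q_p)$ for every $p\notin S$. In particular, the Lie algebra of the kernel of $\Delta$ is isomorphic to that of $\Gamma$ over each of these fields. Apply Theorem~\ref{Thm::BorelSerre} to the action of the general linear group on structure constants. It shows that only finitely many rational Lie algebras, and hence finitely many unipotent groups $F$, occur.

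Fix one such $F$. The corresponding groups $\Delta$ give points of $X(\Q)$ which lie in a single $\bP(\Q_p)$-orbit for each $p\notin S$. By Theorem~\ref{Thm::BorelSerre} and Lemma~\ref{Lem::Coordinates}, they represent finitely many extensions over $\Q$.
\end{proof}

\section{Lattices}\label{Sec::Lattices}

In this section, we classify the marked groups with a given rational completion. Fix a marked group $\Delta$ that is locally isomorphic to $\Gamma$. We now write $N\leq F(\Q)$ for the kernel of $\Delta$, and we put $G=\Delta(\Q)$. By Lemma~\ref{Lem::LocalIso}, we have $D_p=1$ for $p\notin S$.

A \emph{lattice} in $G$ is a finitely generated subgroup $\Lambda$ that maps onto $Q$ and for which $N_\Lambda=\Lambda\cap F(\Q)$ is full. Such a subgroup is a marked group with $\Lambda(k)=\Delta(k)$ for every $k$, so it has the same subgroups $D_p$ as $\Delta$. Let $\cL(\Delta)$ be the set of lattices in $G$ that are locally isomorphic to $\Delta$.

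By Lemma~\ref{Lem::Coordinates}, there is a linear algebraic $\Q$-group $\bA$ with $\bA(k)=\Aut(\Delta(k))$ for every $k$. By the same lemma, $B_p=\Aut(\Delta(\Q_p)/D_p)$ is the group of $\Q_p$-points of a linear algebraic group. Let $O_p$ be the $B_p$-orbit of the subgroup $\Delta_{(p)}\leq\Delta(\Q_p)/D_p$. The group $\bA(\Q_p)$ acts on $O_p$ through \eqref{Eq::Tight}, and the action is transitive for $p\notin S$. Write $\prod'_pO_p$ for the set of families whose $p$-th entry is $\Delta_{(p)}$ for almost all $p$.

\begin{proposition}\label{Prop::Lattices}
The map $\Lambda\mapsto(\Lambda_{(p)})_p$ is an $\bA(\Q)$-equivariant bijection from $\cL(\Delta)$ to $\prod'_pO_p$. Two members of $\cL(\Delta)$ are $Q$-isomorphic if and only if they lie in one $\bA(\Q)$-orbit.
\end{proposition}

The proof rests on the fact that all lattices are commensurable. This is where their finite generation is used.

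\begin{lemma}\label{Lem::Commensurable}
Let $\Lambda,\Lambda'$ be lattices in $G$. Then $\Pi=\langle\Lambda,\Lambda'\rangle$ is a lattice and $[\Pi:\Lambda]$ is finite. This index is the product over all $p$ of the indices $[\Pi_p:\Lambda_p]$, and $[\Pi_p:\Lambda_p]$ is a power of $p$. In particular, $\Lambda_p=\Lambda'_p$ for almost all $p$.
\end{lemma}
\begin{proof}
Clearly $\Pi$ is a lattice. As $\Lambda$ maps onto $Q$, we have $\Pi=\langle\Lambda,f_1,\dots,f_l\rangle$ for some $f_i\in F(\Q)$. The group $M=N_\Pi$ is generated by $N_\Lambda$ and the $\Lambda$-conjugates of the $f_i$. Choose $m\geq1$ with $f_i^m\in N_\Lambda$ for all $i$. Then $M/N_\Lambda[M,M]$ has exponent dividing $m$.

By multilinearity of commutators, $\gamma_j(M)/(\gamma_j(M)\cap N_\Lambda\gamma_{j+1}(M))$ has exponent dividing $m^j$ for each $j$. This group is abelian of finite rank, so it is finite. As $M$ is nilpotent, $[\Pi:\Lambda]=[M:N_\Lambda]$ is finite.

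The product formula follows from Lemma~\ref{Lem::Adeles}. The factor at $p$ is the index of an open subgroup in the pro-$p$ group $M_p/D_p$. Hence $\Lambda_p=\Pi_p$ for almost all $p$, and the same holds for $\Lambda'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Lattices}]
By Lemma~\ref{Lem::LocalIso}(a), a lattice $\Lambda$ is locally isomorphic to $\Delta$ if and only if $\Lambda_{(p)}\in O_p$ for all $p$. Together with Lemma~\ref{Lem::Commensurable}, this shows that the map is well defined. It is clearly equivariant.

For injectivity, we show that $\Lambda=G\cap\bigcap_p\Lambda_p$. Let $g$ lie in the right-hand side. After multiplying by an element of $\Lambda$, we may assume that $g\in F(\Q)$. Then $g$ lies in $(N_\Lambda)_p$ for all $p$, and so $g\in N_\Lambda$ by Lemma~\ref{Lem::Adeles}.

For surjectivity, take a family in $\prod'_pO_p$. Let $\Omega_p\leq\Delta(\Q_p)$ be the preimage of its $p$-th entry, and put $\Lambda=G\cap\bigcap_p\Omega_p$. The group $U_p=\Omega_p\cap F(\Q_p)$ equals $N_p$ for almost all $p$. It is commensurable with $N_p$ for every $p$, since both groups are compact and open modulo $D_p$. By Lemma~\ref{Lem::Adeles}, the group $N_\Lambda=\Lambda\cap F(\Q)$ is full, is commensurable with $N$, and has closure $U_p$ in $F(\Q_p)$.

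For $\delta\in\Delta$, consider the set of $f\in F(\A)$ with $f_p\delta\in\Omega_p$ for all $p$. It is open, and it is non-empty because each $\Omega_p$ maps onto $Q$. So it contains a rational point. Thus $\Lambda$ maps onto $Q$, and its closure in $\Delta(\Q_p)$ is $\Omega_p$.

It remains to show that $\Lambda$ is finitely generated. It contains a lattice $\Lambda'$, generated by lifts of generators of $Q$ and by a finitely generated full subgroup of $N_\Lambda$. By Lemma~\ref{Lem::Commensurable}, the group $N_{\Lambda'}$ is commensurable with $N$, and hence with $N_\Lambda$. So $\Lambda'$ has finite index in $\Lambda$, and $\Lambda\in\cL(\Delta)$.

Finally, a $Q$-isomorphism between lattices extends to their rational completions, that is, to an element of $\bA(\Q)$. This proves the last assertion.
\end{proof}

\begin{lemma}\label{Lem::Stabilisers}
The stabiliser $C_p$ of $\Delta_{(p)}$ in $B_p$ is compact and open. The group $\bA(\A)$ acts on $\prod'_pO_p$ with open stabilisers.
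\end{lemma}
\begin{proof}
Take the lifts $g_i$ in $\Delta$. In the coordinates \eqref{Eq::AutCoordinates}, an element $((f_i),a)\in B_p$ stabilises $\Delta_{(p)}$ if and only if $a$ preserves $N_p/D_p$ and every $f_i$ lies in $N_p/D_p$. As $N_p/D_p$ is compact and open, these conditions define a compact open subgroup.

By Proposition~\ref{Prop::Local}(b), for almost all $p$ the conditions say that $a\in\GL(L\otimes\Z_p)$ and $\log f_i\in L\otimes\Z_p$, for a fixed lattice $L$ in the Lie algebra of $F$. Hence, for any fixed matrix realisation of $\bA$, we have $C_p=\bA(\Z_p)$ for almost all $p$. The second assertion follows.
\end{proof}

\section{The Proofs of Theorems~\ref{Thm::A}, \ref{Thm::B} and~\ref{Thm::C}}\label{Sec::Final}

In this section, we assemble the preceding results and then verify the examples. By Proposition~\ref{Prop::Forms}, there is a finite set $\mathcal{T}$ of marked groups, locally isomorphic to $\Gamma$, which represents all the rational completions that occur. Every marked group that is locally isomorphic to $\Gamma$ is then $Q$-isomorphic to a member of $\cL(\Delta)$ for some $\Delta\in\mathcal{T}$.

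\ThmC*

\begin{proof}
Part (i) follows from Proposition~\ref{Prop::Untwist}, Proposition~\ref{Prop::Local}(c) and Lemma~\ref{Lem::LocalIso}(b). Part (ii) is Proposition~\ref{Prop::Forms}.

We prove (iii). By (i) and Lemma~\ref{Lem::Markings}, the genus is finite if and only if each $\cL(\Delta)$ with $\Delta\in\mathcal{T}$ contains finitely many $Q$-isomorphism classes. Fix $\Delta\in\mathcal{T}$ and use the notation of Section~\ref{Sec::Lattices}. By Proposition~\ref{Prop::Lattices}, these classes are the $\bA(\Q)$-orbits on $\prod'_pO_p$.

By Lemma~\ref{Lem::Stabilisers} and Theorem~\ref{Thm::Borel}, each $\bA(\A)$-orbit is a finite union of $\bA(\Q)$-orbits. As $\bA(\Q_p)$ is transitive on $O_p$ for $p\notin S$, the set of $\bA(\A)$-orbits is
\[
\prod_{p\in S}\bA(\Q_p)\backslash O_p=\prod_{p\in S}\bA(\Q_p)\backslash B_p/C_p.
\]
The group $C_p$ is compact and open. So the factor at $p$ is finite if and only if the translates of some compact subset of $B_p$ under $\bA(\Q_p)$ cover $B_p$. This is the condition that $\Delta(\Q)$ be tight at $p$.
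\end{proof}

\ThmB*

\begin{proof}
Fix $\Delta\in\mathcal{T}$. The group $\bA(\A)$ acts transitively on $\prod'_{p\notin S}O_p$, with open stabilisers. By Theorem~\ref{Thm::Borel}, the group $\bA(\Q)$ has finitely many orbits on this set. Using Proposition~\ref{Prop::Lattices}, choose a member of $\cL(\Delta)$ above one point of each orbit. Let $\mathcal{R}$ be the set of all groups chosen in this way, as $\Delta$ ranges over $\mathcal{T}$. It is a finite subset of $\gen(\Gamma)$.

By Theorem~\ref{Thm::C}(i), every group in $\gen(\Gamma)$ is isomorphic to some $\Lambda\in\cL(\Delta)$ with $\Delta\in\mathcal{T}$. After applying an element of $\bA(\Q)$, we may assume that $\Lambda_p=\Lambda'_p$ for all $p\notin S$, where $\Lambda'\in\cL(\Delta)$ is one of the chosen lattices. Then $\Pi=\langle\Lambda,\Lambda'\rangle$ satisfies $\Pi_p=\Lambda_p=\Lambda'_p$ for all $p\notin S$. By Lemma~\ref{Lem::Commensurable}, the indices of $\Lambda$ and $\Lambda'$ in $\Pi$ are finite and have no prime factor outside $S$.
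\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor::D}]
Suppose first that $\Fit(\Gamma)$ is virtually abelian. Its subgroup $\Fit(\Gamma^\circ)$ is torsion-free, nilpotent and virtually abelian, hence abelian. So the kernel of each $\Delta\in\mathcal{T}$ is abelian as well, and $Q$ acts on its Lie algebra $\ff_p$.

Decompose $\ff_p$ into generalised weight spaces for $Q^\circ$ over an algebraic closure of $\Q_p$. Let $\mathfrak{c}_p$ be the sum of those whose weight takes only unit values. Both $\mathfrak{c}_p$ and the sum of the remaining spaces are defined over $\Q_p$ and invariant under $Q$. The latter sum is $\fd_p$, since every element of $Q$ has a positive power in $Q^\circ$. Hence $\ff_p=\mathfrak{c}_p\oplus\fd_p$, and
\[
\Delta(\Q_p)\cong\big(\Delta(\Q_p)/D_p\big)\times_Q\big(\Delta(\Q_p)/\exp\mathfrak{c}_p\big).
\]
Every automorphism of the first factor extends by the identity on the second. So \eqref{Eq::Tight} is surjective, and $\gen(\Gamma)$ is finite by Theorem~\ref{Thm::C}.

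Now suppose that $\Gamma$ has Hirsch length at most three and that $\Fit(\Gamma)$ is not virtually abelian. Then $\Fit(\Gamma^\circ)$ is a non-abelian torsion-free nilpotent group, so it has Hirsch length three and $Q$ is finite. Thus $\Gamma$ is virtually nilpotent and $S=\emptyset$, so Theorem~\ref{Thm::B} applies.
\end{proof}

It remains to show that the genus can be infinite. The verification is independent of the preceding theory.

\ThmA*

\begin{proof}
Put $V=\Z[1/p]^2$ and $u(a)=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$. In \eqref{Eq::Example}, the element $s^it^j$ acts on $V$ as $p^iu(i+jp^k)$. So $\langle s,t\rangle\cong\Z^2$, and $\Gamma_{p,k}$ is torsion-free and metabelian, of finite rank and of Hirsch length four. It is residually finite, being a finitely generated subgroup of $\GL_3(\Q)$.

Conjugation by $s$ maps the nilpotent group $\Z^2\rtimes\langle t\rangle$ into itself, and $\bigcup_{i\geq0}s^{-i}\Z^2=V$. Thus $\Gamma_{p,k}$ is an ascending HNN extension of a finitely generated nilpotent group, and it is finitely presented.

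Next we distinguish the groups. The derived subgroup lies in $V$ and contains $(s-1)V\supseteq(p-1)^2V$. So $V$ is the preimage of the torsion subgroup of the abelianisation. An isomorphism $\Gamma_{p,k}\to\Gamma_{p,l}$ therefore restricts to an automorphism of $V$, which conjugates one of the two acting groups onto the other in $\GL_2(\Q)$. These two groups must then contain the same scalar matrices. But $p^iu(i+jp^k)$ is scalar if and only if $i=-jp^k$, so the group of scalars for $\Gamma_{p,k}$ is generated by $p^{p^k}$. Hence $k=l$.

Finally, the subgroups $mV$ are characteristic and cofinal among the finite-index subgroups of $V$. So
\[
\widehat{\Gamma_{p,k}}=\Big(\prod_{\ell\neq p}\Z_\ell^2\Big)\rtimes\pZ^2,
\]
where $t^\nu$ acts on $\Z_\ell^2$ as $u(p^k\nu_\ell)$ for $\nu=(\nu_\ell)_\ell\in\pZ$. Let $\lambda\in\pZ^\times$ have components $\lambda_\ell=p^k$ for $\ell\neq p$ and $\lambda_p=1$. Then $t^\lambda$ acts in $\widehat{\Gamma_{p,0}}$ exactly as $t$ acts in $\widehat{\Gamma_{p,k}}$. The map that is the identity on $\widehat V$ and sends $s\mapsto s$ and $t\mapsto t^\lambda$ is therefore an isomorphism $\widehat{\Gamma_{p,k}}\to\widehat{\Gamma_{p,0}}$.
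\end{proof}

\begin{remark}
For $\Gamma=\Gamma_{p,0}$ the failure of tightness can be seen directly. Taking $\Gamma^\circ=\Gamma$, we have $N=V\rtimes\langle t\rangle$, $Q=\langle s\rangle$ and $D_p=\Q_p^2$. The quotient $\Gamma(\Q_p)/D_p$ is $\Q_p\times\Z$, and its automorphism group is the affine group of the line $\Q_p\times\{1\}$. Exactly one point of this line acts on $D_p$ as a scalar. Every automorphism that lifts to $\Gamma(\Q_p)$ fixes that point, and the stabiliser of a point is not cocompact in the affine group.
\end{remark}

\end{document}
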